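\documentclass{amsart}
\usepackage{amssymb}
\def\a{\alpha}
\def\l{\lambda}
\def\e{\varepsilon}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CT}{\mathcal T}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}

\title[Lyapunov exponents of smooth quasiperiodic cocycles]{Uniform Positivity and Sharp H\"older Continuity of Lyapunov Exponents for Smooth Quasiperiodic Schr\"odinger Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v$ be a $C^k$ potential on the circle that takes each value at most $k$ times, counted with multiplicity. Every smooth Morse function has this property for some $k$. For every frequency with $\beta(\a)<\infty$ and every large coupling $\l$, we prove that the Lyapunov exponent is at least $\log\l-C$ at all energies. We also prove that it is $1/k$-H\"older continuous, as is the integrated density of states. This removes the cosine-type condition from the theorem of Wang and Zhang. The assumptions are optimal. If $\beta(\a)=\infty$, a generic smooth potential has zero exponent at the top of the spectrum. The lower bound also fails for potentials of class $C^{k-1}$, even for Morse functions.
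\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $\T=\R/\Z$. A potential $v:\T\to\R$, a coupling constant $\l>0$, an irrational frequency $\a$ and a phase $x\in\T$ determine an operator on $\ell^2(\Z)$:
$$
(H_xu)_n=u_{n+1}+u_{n-1}+\l v(x+n\a)u_n .
$$
For continuous $v$, its spectrum $\Sigma$ is the same for all $x$. Solutions of $H_xu=zu$ are propagated by the Schr\"odinger cocycle
$$
A(x)=\begin{pmatrix}z-\l v(x)&-1\\1&0\end{pmatrix},\qquad A_n(x)=A(x+(n-1)\a)\cdots A(x).
$$
Its Lyapunov exponent is
$$
L(z)=L(z,\l)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x)\|\,dx .
$$
By Kingman's theorem, $\frac1n\log\|A_n(x)\|\to L(z)$ for almost every $x$. As an infimum of continuous functions, $L$ is upper semicontinuous in $(z,\l v)\in\C\times C^0$. The integrated density of states $N$ is the distribution function of the spectral measure of $(H_x,\delta_0)$, averaged over $x$. It is continuous, and it is tied to $L$ by the Thouless formula
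\beq\label{thouless}
L(z)=\int\log|z-E'|\,dN(E'),\qquad z\in\C .
\eeq

\subsection{Statement of Main Results}
Write $\|x\|_\T=\dist(x,\Z)$, let $p_s/q_s$ be the convergents of $\a$, and put
$$
\beta(\a)=\limsup_{n\to\infty}\frac{-\log\|n\a\|_\T}{n}=\limsup_{s\to\infty}\frac{\log q_{s+1}}{q_s}.
$$
Diophantine numbers have $\beta(\a)=0$.

\begin{defi}
A function $g\in C^k(\T,\C)$ \emph{has at most $k$ zeros} if there are no distinct points $z_1,\dots,z_r$ and positive integers $m_1,\dots,m_r$ with $\sum m_i=k+1$ such that $g^{(j)}(z_i)=0$ for all $i$ and all $0\le j<m_i$.
\end{defi}

\begin{theorem}\label{t.main}
Let $\beta(\a)<\infty$, $k\ge2$ and $v\in C^k(\T,\R)$. Let $\CJ\subset\R$ be a closed interval, possibly all of $\R$, such that $v-t$ has at most $k$ zeros for every $t\in\CJ$. Then there are $\l_0$ and $C$ such that
$$
L(E,\l)\ge\log\l-C\qquad\text{for all }\l\ge\l_0\text{ and }E\in\l\CJ .
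$$
\end{theorem}

\begin{theorem}\label{t.cont}
Under the same assumptions there are $\l_0$ and $C$ such that, for $\l\ge\l_0$ and $E,E'\in\l\CJ$,
\begin{gather}
|L(E)-L(E')|+|N(E)-N(E')|\le C\left(\frac{|E-E'|}{\l}\right)^{1/k},\label{holder}\\
\left|L(E)-\int_\T\log|E-\l v(x)|\,dx\right|\le C\l^{-1/k}.\label{asymp}
\end{gather}
In both theorems, $\l_0$ and $C$ are uniform over a $C^k$ neighborhood of $v$.
\end{theorem}

Rolle's theorem, together with compactness of $\T$, gives the following.

\begin{corollary}\label{c.morse}
Let $\beta(\a)<\infty$. Theorems~\ref{t.main} and~\ref{t.cont} hold at all energies if $v$ is a $C^k$ Morse function with $k$ critical points. They hold at all energies, for some $k$, if $v\in C^\infty$ and at each point some derivative $v^{(j)}$, $j\ge1$, is nonzero.
\end{corollary}

The next two theorems show that neither the condition on $\a$ nor the smoothness of $v$ can be weakened. \emph{Generic} means belonging to a dense $G_\delta$ set.

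\begin{theorem}\label{t.liouville}
Let $\beta(\a)=\infty$. For generic $v\in C^\infty(\T,\R)$ and every rational $\l>0$, we have $L(\max\Sigma,\l)=0$, and $N$ is not H\"older continuous.
\end{theorem}

Morse functions with a given number of critical points form an open set. Thus $\beta(\a)<\infty$ is \emph{equivalent} to the statement that every smooth Morse potential has uniformly positive exponent at all large couplings.

On the circle, the number of zeros counted with multiplicity is even, so only even $k$ matter. Put $\Theta(\a)=\limsup q_{s+1}\|q_s\a\|_\T$. Since $0\le1-q_{s+1}\|q_s\a\|_\T\le q_s/q_{s+2}$, we always have $\Theta(\a)\ge\frac12$. Moreover $\Theta(\a)=1$ if $\a$ has unbounded partial quotients, hence for almost every $\a$.

\begin{theorem}\label{t.smooth}
Let $\beta(\a)<\infty$ and let $k\ge2$ be even. For generic $v$ in a $C^{k-1}$ neighborhood of $\sin\pi kx$,
$$
\liminf_{\l\to\infty}\frac{L(0,\l)}{\log\l}\le1-\Theta(\a)\le\frac12 .
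$$
\end{theorem}

These potentials have exactly $k$ zeros, all simple. For $k\ge4$ they are Morse functions with $k$ critical points. So no fixed number of derivatives suffices for all Morse potentials.

\subsection{Remarks on Positivity of Lyapunov exponents}
Positivity at large coupling is due to Herman \cite{He} for trigonometric polynomials and to Sorets--Spencer \cite{SS} for analytic potentials. Klein \cite{Kl} treated Gevrey potentials with no flat point and strongly Diophantine frequencies; see also Eliasson \cite{El}. Bjerkl\"ov \cite{B1} and Chan \cite{Ch} treated general finitely smooth potentials, but had to exclude parameters or vary the potential.

For a fixed finitely smooth potential on the circle and all energies, the results known to us concern the \emph{cosine-type} class, that is, Morse functions with two critical points. They begin with Sinai \cite{Si} and Fr\"ohlich--Spencer--Wittwer \cite{FSW}; see also \cite{B2}. The closest work is that of Wang and Zhang \cite{WZ}. They proved $L>(1-\epsilon)\log\l$ for $C^2$ cosine-type potentials and Diophantine $\a$, and Liang--Kung \cite{LK} extended this to $\beta(\a)<\infty$. The survey \cite{JM} singles out the removal of the cosine-type condition as a serious challenge. Corollary~\ref{c.morse} removes it. The case $k=2$ is the class of \cite{WZ}, for which (\ref{asymp}) determines $L$ up to $O(\l^{-1/2})$.

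\subsection{Remarks on Regularity of Lyapunov exponents}
For $C^2$ cosine-type potentials, \cite{WZ} gives weak H\"older continuity. Liang--Wang--You \cite{LWY} obtained a small H\"older exponent for $\beta(\a)<\infty$, and Xu--Ge--Wang \cite{XGW} obtained the exponent $1/2$ for Diophantine $\a$. It was guessed in \cite{LWY} that H\"older continuity fails in general when $\beta(\a)=\infty$. Theorem~\ref{t.liouville} confirms this for every such $\a$; see \cite{ALSZ} for related examples with the almost Mathieu operator.

For analytic potentials, H\"older continuity goes back to Goldstein--Schlag \cite{GS1}. Exponents governed by a count of zeros, or by Avila's acceleration, appear in \cite{GS2,HS,CSZ}. Ge--You--Zhao \cite{GYZ} used the number of real zeros, as we do, for large trigonometric polynomials. All these arguments rely on analyticity.

The exponent in (\ref{holder}) is optimal. For even $k$, Diophantine $\a$ and large $\l$, Ye--You \cite{YY} construct potentials close to $(2\cos2\pi x-2)^{k/2}$ for which $N$ has exact local exponent $1/k$ at a spectral edge. Some nondegeneracy of $v$ is also needed, by the discontinuity examples of Wang--You \cite{WY} and Xu--Zhang \cite{XZ}.

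\subsection{The Method and Further Developments}
The induction of \cite{WZ} follows two critical points and classifies the resonances between them. We classify no resonances. Instead we prove that a transfer matrix cannot be very small at $k+1$ points that are unrelated under the rotation. Smallness is measured by divided differences, so that nearby points count as a multiple zero. A counterexample at one scale is split among a bounded number of shorter blocks and then reassembled into a counterexample at a smaller scale. The number $k+1$ never changes, and so no derivatives are lost.

Several ingredients have precedents. Control of the number of zeros across scales is central to \cite{WZ,GS2,CSZ}. Lemma~\ref{l.overlap} plays the role of the Avalanche Principle of \cite{GS1}. The records in Lemma~\ref{l.growth} are Pliss times. Proposition~\ref{p.green} is a quasiperiodic analogue of the a priori bound of Aizenman--Molchanov \cite{AM}. Section~\ref{s.liouville} is a WKB construction. The last step of Section~\ref{s.smooth} uses the exchange of stable and unstable directions, as in \cite{WY}.

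We do not treat several frequencies or Anderson localization. Theorem~\ref{t.smooth} disproves the bound $(1-\epsilon)\log\l$, but it does not decide whether the exponent can vanish in that setting.

\subsection{Structure of the Paper}
Section~\ref{s.prelim} states five elementary lemmas, which are proved in Appendix~\ref{s.app}. Section~\ref{s.start} starts the induction and Section~\ref{s.ind} carries it out. Theorems~\ref{t.main}--\ref{t.smooth} are proved in Sections~\ref{s.pos}--\ref{s.smooth}, in that order.

\section{{\bf Preliminaries}}\label{s.prelim}

In Sections~\ref{s.prelim}--\ref{s.cont} we assume the hypotheses of Theorem~\ref{t.main}. Fix $b\ge1$ such that
\beq\label{arith}
\|n\a\|_\T\ge e^{-b|n|}\qquad\text{for all }n\ne0 .
\eeq
Constants $C_k$ depend only on $k$. Constants $C$ may also depend on $b$, on $\|v\|_{C^k}$ and on the number $\sigma_0$ in Lemma~\ref{l.norm}, but not on $\l$, the energy or the scale. This gives the uniformity claimed in Theorem~\ref{t.cont}.

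We use the norm $\|g\|_{C^k}=\sum_{j\le k}\sup|g^{(j)}|/j!$. For a function $g$ on a finite set $Y\subset\T$, let
$$
\|g\|_Y=\inf\{\|\tilde g\|_{C^k}:\ \tilde g|_Y=g\},
$$
with $\|g\|_\varnothing=0$. For matrices and tensors, these norms and the pointwise modulus $|\cdot|$ are summed over all entries. All of them are submultiplicative, and $\|g\|_Y$ increases with $Y$.

Write $z=\l t$ and let
$$
\CT=\{t\in\C:\ \operatorname{Re}t\in\CJ,\ |t|\le\|v\|_\infty+2\}.
$$
If $|t|>\|v\|_\infty+2$ and $\l\ge2$, then $\dist(z,\Sigma)\ge\l$, and our estimates will be trivial. So let $t\in\CT$. Fix $c_0>0$ such that $f=c_0(t-v)$ satisfies $\|f\|_{C^k}\le\frac12$ for all $t\in\CT$, and put
$$
\e=\frac{c_0}\l\le\frac14,\qquad M=\e A=\begin{pmatrix}f&-\e\\ \e&0\end{pmatrix}.
$$
For an interval of integers $I=[a,a')$, let $M_I(x)=M(x+(a'-1)\a)\cdots M(x+a\a)$, with $M_\varnothing=\mathrm{Id}$. For $\varnothing\ne I\subset I'$ we have
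\beq\label{mono}
\|M_I\|_{C^k}\le1,\qquad \det M_I=\e^{2|I|},\qquad \|M_{I'}\|_Y\le\|M_I\|_Y .
\eeq

\begin{lemma}\label{l.norm}
Let $Y\subset\T$ have at most $k+1$ points, and let $0<\rho\le1$.
\begin{itemize}
\item[(a)] $Y$ lifts to points $y_0,\dots,y_r$ in a real interval of length at most $1-\frac1{k+1}$. For any such lift and any ordering, $\|g\|_Y$ is comparable, within a factor $C_k$, to the largest of the divided differences $|g[y_0,\dots,y_j]|$, $0\le j\le r$.
\item[(b)] If $Y$ is a union of sets $Y_i$ at mutual distances at least $\rho$, then $\|g\|_Y\le C_k\rho^{-k}\max_i\|g\|_{Y_i}$.
\item[(c)] If $g$ is scalar, $\|g\|_Y\le2$ and $\min_Y|g|\ge\rho$, then $\|1/g\|_Y\le C_k\rho^{-k-1}$.
\item[(d)] There is $\sigma_0>0$ such that $\|f\|_Y\ge\sigma_0$ whenever $t\in\CT$ and $|Y|=k+1$.
\end{itemize}
\end{lemma}

The next lemma says that the approximate zeros of a product are shared among its factors.

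\begin{lemma}\label{l.split}
Let $|Y|\le k+1$ and $0<\sigma\le1$. Let $F_1,\dots,F_p$ be scalar or $2\times2$ matrix functions with $\|F_i\|_Y\le1$ and $\|F_1\otimes\dots\otimes F_p\|_Y\le\sigma$. Then there is a partition $Y=Y_1\sqcup\dots\sqcup Y_p$, with empty parts allowed, such that
$$
\|F_i\|_{Y_i}\le C(k,p)\,\sigma^{1/p^{k+1}}\qquad\text{for all }i.
$$
\end{lemma}

\begin{lemma}\label{l.overlap}
For $2\times2$ matrices $P,\Gamma,Q$,
\beq\label{rankone}
(P\Gamma)_{ij}(\Gamma Q)_{hl}-(P\Gamma Q)_{il}\Gamma_{hj}=\pm\det\Gamma\cdot P_{i,3-h}\,Q_{3-j,l}.
\eeq
In particular, let $a\le c<d\le e$ be integers. After a permutation of its entries, $M_{[c,e)}\otimes M_{[a,d)}$ differs from $M_{[a,e)}\otimes M_{[c,d)}$ by at most $4\e^{2(d-c)}$ in $C^k$.
\end{lemma}

The last two lemmas concern only the rotation.

\begin{lemma}\label{l.visits}
Let $h\ge2$, and let $q$ be the largest denominator $q_s<h$. Among $h$ consecutive points of an orbit, an arc of length $\rho$ contains at most $2h/q+4h\rho$. It contains at most one if $\rho<e^{-bq}$.
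\end{lemma}

Put $R=(10k)^{k+1}$, and let $K\ge5bR$ be a constant, to be fixed in Section~\ref{s.start}.

\begin{defi}
A set $Y\subset\T$ is \emph{$\ell$-wandering} if $\dist(Y,Y+n\a)\ge e^{-K\ell}$ for all $0<|n|\le4\ell$.
\end{defi}

The points of a wandering set may be arbitrarily close to each other.

\begin{lemma}\label{l.align}
Let $x_0,\dots,x_k\in\T$ and let $r\ge1$ be an integer. There are integers $\ell'$ and $n_0,\dots,n_k$, with $2r\le\ell'<Rr$ and $|n_i|\le\ell'/2$, such that $\{x_i+n_i\a\}_i$ is $\ell'$-wandering.
\end{lemma}

\section{{\bf Getting started}}\label{s.start}

Let $B=B(k)\ge R$ be a large integer, and put
$$
K=20Bb,\qquad W_\ell=M_{[-\ell,\ell)}.
$$
Finitely many lower bounds on $B$, all depending only on $k$, will be imposed. The constants $C_k$ never depend on $B$. For large $B$, Lemma~\ref{l.norm}(b) gives
\beq\label{glue}
\|g\|_Y\le e^{(k+1)K\ell}\max_i\|g\|_{Y_i}
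\eeq
whenever the parts $Y_i$ are at mutual distances at least $e^{-K\ell}$, $\ell\ge1$.

\begin{lemma}[The starting lemma]\label{l.start}
There is $S_*\ge1$ such that $\|W_\ell\|_Y\ge e^{-S_*}$ whenever $\e\le e^{-S_*}$, $1\le\ell\le2B$, and $Y$ is an $\ell$-wandering set of $k+1$ points.
\end{lemma}

\begin{proof}
Suppose that $\|W_\ell\|_Y<\sigma$ and $\e\le\sigma$, where $\sigma$ is small. The upper left entry of $W_\ell$ equals $\prod_{-\ell\le n<\ell}f(\cdot+n\a)$ up to $C\e$ in $C^k$. Lemma~\ref{l.split} gives a partition $Y=\bigsqcup Y_n$ with $\|f\|_{Y_n+n\a}\le C\sigma^c$, where $c=(4B)^{-k-1}$. Since $Y$ is wandering, the sets $Y_n+n\a$ are at mutual distances at least $e^{-K\ell}$. Their union $Y'$ therefore has $k+1$ points, and $\|f\|_{Y'}\le C\sigma^c$ by (\ref{glue}). If $\sigma=e^{-S_*}$ is small enough, this contradicts Lemma~\ref{l.norm}(d).
\end{proof}

We now fix
\beq\label{constants}
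D=S_*+(k+1)K,\qquad S=B(D+2).
\eeq
From here on, $\l$ is so large that $\e$ is small in terms of all these constants. In particular, $\e\le e^{-BS}$.

\section{{\bf The Induction}}\label{s.ind}

\subsection{Statement of the Induction Theorem}

\begin{theorem}\label{t.ind}
For every $\ell\ge1$,
\begin{equation}\tag{$P_\ell$}
\|W_\ell\|_Y\ge e^{-S\ell}\quad\text{for every $\ell$-wandering set $Y$ of $k+1$ points.}
\end{equation}
\end{theorem}

Lemma~\ref{l.start} gives $(P_\ell)$ for $\ell\le2B$. We first show that these statements force growth along orbits.

\subsection{Growth away from bad points}
Let $m_j=2^j$, $D_0=D$, and $D_j=2Sm_j$ for $j\ge1$. Call $x$ \emph{$j$-bad} if $|W_{m_j}(x)|<e^{-D_j}$.

\begin{lemma}\label{l.cover}
Assume $(P_{m_j})$. There is a set $\mathcal C_j\subset\T$ of at most $k$ points such that every $j$-bad $x$ satisfies $\dist(x+n\a,\mathcal C_j)<e^{-Km_j}$ for some $|n|\le4m_j$.
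\end{lemma}

\begin{proof}
Choose $j$-bad points one after another, each violating the conclusion for the set of its predecessors. Suppose that $k+1$ points can be chosen. They are $e^{-Km_j}$-separated and, using (\ref{arith}), they form an $m_j$-wandering set $Y$. By (\ref{glue}), $\|W_{m_j}\|_Y<e^{(k+1)Km_j-D_j}$. This contradicts Lemma~\ref{l.start} if $j=0$, and $(P_{m_j})$ if $j\ge1$.
\end{proof}

\begin{lemma}\label{l.growth}
Let $J\ge1$ and assume $(P_{m_j})$ for all $j<J$. Let $h\ge m_J$, and let $I=[a,a')$ have length between $1$ and $h$. If no point $x+n\a$ with $n\in I$ is $J$-bad, then
$$
|M_I(x)|\ge\exp\big(-C_kS(m_J+h/B)\big).
$$
\end{lemma}

\begin{proof}
For $n\ge a$ put $\psi(n)=|M_{[a,n)}(x)|$. This sequence is positive and nonincreasing, and $\psi(a)=2$. Call $n$ a \emph{record} if $\psi(n)e^{4Sn}\ge\psi(n')e^{4Sn'}$ for all $a\le n'\le n$. We claim that for every record $n$ and every $m\ge1$,
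\beq\label{record}
\psi(n+m)\ge\tfrac12\big(|W_m(x+n\a)|-\e^{2m}e^{4Sm}\big)\psi(n).
\eeq
If $n-m\ge a$, apply (\ref{rankone}) with $P=M_{[n,n+m)}$, $\Gamma=M_{[n-m,n)}$ and $Q=M_{[a,n-m)}$. This gives
$$
|W_m(x+n\a)|\,\psi(n)\le\psi(n+m)+\e^{2m}\psi(n-m),
$$
and $\psi(n-m)\le e^{4Sm}\psi(n)$ because $n$ is a record. If $n-m<a$, then $|W_m(x+n\a)|\le\psi(n+m)$ and $\psi(n)\le2$. The claim follows.

For $n\in I$, let $j(n)\le J$ be the least $j$ such that $x+n\a$ is not $j$-bad. If $n$ is a record and $j=j(n)$, then (\ref{record}) gives
$$
\psi(n+m_j)\ge\tfrac14e^{-D_j}\psi(n)\ge e^{-4Sm_j}\psi(n).
$$
Hence the next record $n^+$ satisfies $n^+\le n+m_j$. By the definition of a record, $\psi(n^+)\ge e^{-4S(n^+-n)}\psi(n)$. If $j=0$, we have the better bound $\psi(n^+)\ge e^{-D-2}\psi(n)$. Following the records from $a$ until they reach or pass $a'$, we obtain
\beq\label{loss}
-\log\psi(a')\le(D+2)h+4S|U|,\qquad U=\bigcup_{n\in I,\ j(n)\ge1}[n,n+m_{j(n)}).
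\eeq

It remains to bound $|U|$. If $j(n)=j+1$, then $x+n\a$ is $j$-bad. By Lemma~\ref{l.cover} there is $n'$ with
$$
|n'-n|\le4m_j,\qquad \dist(x+n'\a,\mathcal C_j)<e^{-Km_j}.
$$
Let $\nu_j$ be the number of integers $n'$ that arise in this way. Then $|U|\le11\sum_{j<J}m_j\nu_j$. All these $n'$ lie in an interval of length $5h$. Let $q$ be the largest denominator below $5h$. By Lemma~\ref{l.visits}, $\nu_j\le k$ if $Km_j>2bq$, and otherwise $\nu_j\le k(10h/q+40he^{-Km_j})$. Therefore
$$
\sum_{j<J}m_j\nu_j\le km_J+\frac{10kh}{q}\cdot\frac{4bq}K+40kh\sum_{m\ge1}me^{-Km}\le C_k\Big(m_J+\frac hB\Big).
$$
Since $D+2=S/B$, the lemma follows from (\ref{loss}).
\end{proof}

\subsection{Proof of the Induction}
Let $\ell>2B$ and assume $(P_m)$ for all $m<\ell$. Suppose that $Y$ is an $\ell$-wandering set of $k+1$ points with $\|W_\ell\|_Y<e^{-S\ell}$. Choose $J\ge1$ such that $\mu=m_J$ satisfies $\mu\le\ell/B<2\mu$.

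\smallskip\noindent{\bf Step 1: locating the bad times.}
Call $n\in[-\ell,\ell]$ a \emph{bad time} if $y+n\a$ is $J$-bad for some $y\in Y$. By Lemma~\ref{l.cover}, each bad time is within $4\mu$ of an integer $n'$ such that $\|y+n'\a-c\|_\T<e^{-K\mu}$ for some $(y,c)\in Y\times\mathcal C_J$. We have $|n'|\le2\ell$ and $2e^{-K\mu}<e^{-4b\ell}$. So by (\ref{arith}), each pair $(y,c)$ admits at most one such $n'$. Let $Z$ consist of these integers $n'$ together with $\pm\ell$. Then
$$
|Z|\le p_0:=k(k+1)+2,\qquad Z\subset[-\ell-4\mu,\ell+4\mu].
$$

Start with $r=10\mu$. As long as two points of $Z$ are at distance less than $Rr$, delete one of them and replace $r$ by $(2R+1)r$. After fewer than $p_0$ steps we reach points $z_1<\dots<z_p$, $p\le p_0$, and an even integer $r$ with
$$
z_{i+1}-z_i\ge Rr,\qquad \ell/B\le r\le C_k\ell/B .
$$
At every stage, the bad times and $\pm\ell$ are at distance less than $r/2$ from $Z$.

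\smallskip\noindent{\bf Step 2: factorization.}
Put
$$
I_i=[z_i-r,z_i+r),\qquad I_i'=[z_i+r/2,z_{i+1}-r/2).
$$
The chain $I_1,I_1',I_2,\dots,I_{p-1}',I_p$ covers $[-\ell,\ell)$, and consecutive members overlap in $r/2$ sites. Apply Lemma~\ref{l.overlap} $2p-2$ times and use (\ref{mono}). Since $\e^r\le e^{-S\ell}$, we get
$$
\Big\|\bigotimes_{i\le p}M_{I_i}\otimes\bigotimes_{i<p}M_{I_i'}\Big\|_Y\le\|W_\ell\|_Y+8p\,\e^r\le C_ke^{-S\ell}.
$$
Each $I'=I_i'$ lies in $[-\ell,\ell]$ and contains no bad time. Lemma~\ref{l.growth}, with $h=2\ell$, gives $|M_{I'}|\ge e^{-C_kS\ell/B}$ on $Y$. Let $g$ be the sum of the squared moduli of the entries of $M_{I'}$. By Lemma~\ref{l.norm}(c), $\|1/g\|_Y\le e^{C_kS\ell/B}$. Any tensor $F$ is recovered by contracting $F\otimes M_{I'}$ with $\overline{M_{I'}}/g$, so
$$
\|F\|_Y\le e^{C_kS\ell/B}\|F\otimes M_{I'}\|_Y .
$$
We remove the factors $M_{I'_i}$ one at a time. For large $B$, this leaves
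$$
\|M_{I_1}\otimes\dots\otimes M_{I_p}\|_Y\le e^{-S\ell/2}.
$$
By Lemma~\ref{l.split}, there is a partition $Y=\bigsqcup Y_i$ with
\beq\label{pieces}
\|M_{I_i}\|_{Y_i}\le C_ke^{-\kappa S\ell/2},\qquad \kappa=p_0^{-k-1}.
\eeq
It is essential that $\kappa$ does not depend on $B$.

\smallskip\noindent{\bf Step 3: reassembling at a smaller scale.}
Apply Lemma~\ref{l.align} to the $k+1$ points $y+z_i\a$, $y\in Y_i$. We obtain $\ell'\in[2r,Rr)$ and integers $n(y)$, with $|n(y)-z_i|\le\ell'/2$ for $y\in Y_i$, such that
$$
Y'=\{y+n(y)\a:\ y\in Y\}
$$
is $\ell'$-wandering. For large $B$ we have $\ell'\le\kappa\ell/4$ and $|n(y)|\le2\ell$.

Let $Y^n=\{y:n(y)=n\}$. Since $z_{i+1}-z_i>\ell'$, each nonempty $Y^n$ lies in a single $Y_i$, and then $I_i\subset[n-\ell',n+\ell')$. By (\ref{mono}) and (\ref{pieces}),
$$
\|W_{\ell'}\|_{Y^n+n\a}\le C_ke^{-\kappa S\ell/2}.
$$
Since $Y$ is $\ell$-wandering, the sets $Y^n+n\a$ are at mutual distances at least $e^{-K\ell}$. So $Y'$ has $k+1$ points. By (\ref{constants}), $(k+1)K\le S/B$. Thus (\ref{glue}) gives, for large $B$,
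$$
\|W_{\ell'}\|_{Y'}\le C_ke^{S\ell/B-\kappa S\ell/2}<e^{-\kappa S\ell/4}\le e^{-S\ell'}.
$$
This contradicts $(P_{\ell'})$ and proves Theorem~\ref{t.ind}. \qed

\section{{\bf Large Deviation and Uniform Positivity: Proof of Theorem~\ref{t.main}}}\label{s.pos}

\begin{lemma}\label{l.measure}
Let $n\ge1$, let $X\subset\T$ be measurable, and let $\Psi$ be a matrix function on $X$ with $|\Psi|\le s$. Suppose that $\|\Psi-M_{[-n,n]}\|_Y\le\frac12e^{-S(n+1)}$ for every set $Y\subset X$ of $k+1$ points. Then
$$
\Leb(X)\le Ce^{2Sn}s^{1/k}.
$$
\end{lemma}

\begin{proof}
Cover $\T$ by at most $2e^{K(n+1)}$ arcs of length $e^{-K(n+1)}$. By (\ref{arith}), each arc is $(n+1)$-wandering. Suppose that an arc contains a set $Y\subset X$ of $k+1$ points that are $\rho$-separated. Then $(P_{n+1})$, (\ref{mono}) and Lemma~\ref{l.norm}(b) give
$$
\tfrac12e^{-S(n+1)}\le\|\Psi\|_Y\le C_k\rho^{-k}s .
$$
Hence the part of $X$ in each arc is covered by $k$ intervals of length $C(e^{Sn}s)^{1/k}$. Sum over the arcs and use $K\le S$.
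\end{proof}

An interval $I$ of length $n\ge1$ can be translated into $[-n,n]$. Taking $\Psi=M_{[-n,n]}$ and using (\ref{mono}), we obtain the large deviation estimate
\beq\label{ldt}
\Leb\{x:|M_I(x)|<s\}\le Ce^{2S|I|}s^{1/k}\qquad(s>0).
\eeq
For $s=e^{-3kS|I|}$, the right side is $Ce^{-S|I|}$. By the Borel--Cantelli lemma, almost every $x$ satisfies $|M_{[0,n)}(x)|\ge e^{-3kSn}$ for all large $n$. Since $A_n=\e^{-n}M_{[0,n)}$, we conclude that $L\ge\log\l-\log c_0-3kS$ for $t\in\CT$. If $|t|>\|v\|_\infty+2$, then (\ref{thouless}) gives $L\ge\log\l$. \qed

\section{{\bf Continuity: Proof of Theorem~\ref{t.cont}}}\label{s.cont}

\subsection{Stable and unstable directions}
Let $M_m^+=M_{[1,m]}$ and $M_m^-=M_{[-m,-1]}$, and put
$$
\Pi_m^+=\frac{(M_m^+)^*M_m^+}{\operatorname{tr}\,(M_m^+)^*M_m^+},\qquad
\Pi_m^-=\frac{M_m^-(M_m^-)^*}{\operatorname{tr}\,M_m^-(M_m^-)^*}.
$$
Given $S'\ge1$ and $n\ge1$, define
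$$
X_n=\{x:\ |M_m^+(x)|\ge e^{-S'm}\text{ and }|M_m^-(x)|\ge e^{-S'm}\text{ for all }m\ge n\}.
$$

\begin{lemma}\label{l.directions}
There is $C_1=C_1(k)$ such that the following holds if $e^{C_1S'}\le1/\e$. On $X_n$, the matrices $\Pi_m^\pm$ converge to rank one orthogonal projections $\Pi^\pm$. For every $Y\subset X_n$ with $|Y|\le k+1$,
$$
\|M_n^+\Pi^+-M_n^+\|_Y+\|\Pi^-M_n^--M_n^-\|_Y\le(\e^2e^{C_1S'})^n\le\e^n .
$$
\end{lemma}

\begin{proof}
Let $m\ge n$, $\Gamma=M_m^+$ and $\Gamma'=M^+_{m+1}$. Put $g=\operatorname{tr}\Gamma^*\Gamma$ and $g'=\operatorname{tr}\Gamma'^*\Gamma'$. Consider the product of an entry of $\Gamma$ or $\Gamma'$ with an entry of $\Gamma$. By (\ref{rankone}) with $Q=\mathrm{Id}$, exchanging the two column indices changes this product by $O(\e^{2m})$ in $C^k$. The same holds for the complex conjugates. Consequently
$$
\Gamma\Gamma^*\Gamma=g\Gamma+O(\e^{2m}),\qquad g\,\Gamma'^*\Gamma'=g'\,\Gamma^*\Gamma+O(\e^{2m}).
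$$
Dividing by $g$ and $gg'$ with the help of Lemma~\ref{l.norm}(c), we get
$$
\|M^+_m\Pi_m^+-M_m^+\|_Y+\|\Pi^+_{m+1}-\Pi^+_m\|_Y\le C_k\e^{2m}e^{4(k+1)S'(m+1)}.
$$
Now sum over $m\ge n$. The limit $\Pi^+$ is Hermitian, with trace $1$ and determinant $0$. The same argument applies to the adjoints of $M_m^-$.
\end{proof}

\subsection{A weak type estimate}
Let $G(x,z)=\langle\delta_0,(H_x-z)^{-1}\delta_0\rangle$.

\begin{prop}\label{p.green}
If $\l$ is large, $\operatorname{Im}z>0$ and $\operatorname{Re}z\in\l\CJ$, then
$$
\Leb\{x:|G(x,z)|>\tau\}\le C(\l\tau)^{-1/k}\qquad\text{for all }\tau>0 .
$$
\end{prop}

\begin{proof}
If $t\notin\CT$, then $|G|\le1/\l$ and there is nothing to prove. Let $t\in\CT$ and $S'=3kS$. By (\ref{ldt}), $\bigcup X_n$ has full measure. Put $X_0=\varnothing$. On $X_n\setminus X_{n-1}$ we have
\beq\label{gain}
|M_n^+|\,|M_n^-|\le e^{-S'(n-1)}.
\eeq
This is trivial for $n=1$. For $n\ge2$ it holds because one of $|M_{n-1}^\pm|$ is less than $e^{-S'(n-1)}$.

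By Lemma~\ref{l.directions}, $\Psi=M_n^+\Pi^+M\Pi^-M_n^-$ satisfies $\|\Psi-M_{[-n,n]}\|_Y\le3\e^n$ for all $Y\subset X_n$ with $|Y|=k+1$. So Lemma~\ref{l.measure} and (\ref{gain}) give
$$
\Leb\{x\in X_n\setminus X_{n-1}:\ |\Pi^+M\Pi^-|\le s\}\le Ce^{2Sn}\big(se^{-S'(n-1)}\big)^{1/k}\le Ce^{-Sn}s^{1/k}.
$$
Summing over $n$, we obtain
\beq\label{angle}
\Leb\{x:|\Pi^+M\Pi^-|\le s\}\le Cs^{1/k}.
\eeq

Fix $x\in\bigcup X_n$. Let $u^\pm$ be nonzero solutions of $H_xu=zu$ that are square summable at $\pm\infty$, and let $\xi_n^\pm=(u^\pm_n,u^\pm_{n-1})^T$. For every fixed vector $w$,
$$
M_m^+\xi_1^+=\e^m\xi^+_{m+1}=O(\e^m),\qquad \det(\xi_0^-,M_m^-w)=\e^m\det(\xi^-_{-m},w)=O(\e^m).
$$
Since $|M_m^\pm|\ge e^{-S'm}$ for large $m$, the kernel of $\Pi^+$ is spanned by $\xi_1^+$, and the range of $\Pi^-$ is spanned by $\xi_0^-$. Also $M\xi_0^-=\e\xi_1^-$. So the Euclidean operator norm of $\Pi^+M\Pi^-$ is
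$$
\frac{\e\,|\det(\xi_1^+,\xi_1^-)|}{\|\xi_1^+\|_2\,\|\xi_0^-\|_2}\le\frac{\e\,|\det(\xi_1^+,\xi_1^-)|}{|u_0^+u_0^-|}=\frac\e{|G(x,z)|}.
$$
The proposition now follows from (\ref{angle}).
\end{proof}

\subsection{Continuity of Lyapunov exponents}
On the upper half plane, let $w(z)=\int\log(E'-z)\,dN(E')$. Then $w'(z)=-\int G(x,z)\,dx$, and $w(E+i\eta)\to L(E)-i\pi N(E)$ as $\eta\downarrow0$. We have $|G|\le1/\eta$ and $k\ge2$. So for $E\in\l\CJ$, Proposition~\ref{p.green} gives
\beq\label{wprime}
|w'(E+i\eta)|\le C\int_0^{1/\eta}(\l\tau)^{-1/k}d\tau\le C\l^{-1/k}\eta^{1/k-1}.
\eeq
Take $\eta=|E-E'|$ and integrate along the polygon with vertices $E$, $E+i\eta$, $E'+i\eta$, $E'$. This proves (\ref{holder}).

For (\ref{asymp}), let $z=E+4i$. By (\ref{wprime}), $|L(E)-L(z)|\le C\l^{-1/k}$. By the contraction principle, the equation $m(x)=z-\l v(x)-1/m(x-\a)$ has a continuous solution with $\operatorname{Im}m\ge4$. It defines an expanding invariant section of the cocycle, so
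$$
L(z)=\int\log|m|\,dx=\int\log|z-\l v|\,dx+O\Big(\int\frac{dx}{|z-\l v|}\Big).
$$
Parts (b) and (d) of Lemma~\ref{l.norm} give $\Leb\{|E-\l v|\le s\}\le C(s/\l)^{1/k}$ for all $s>0$. Hence the error term is $O(\l^{-1/k})$, and so is $\int\log\big(|z-\l v|/|E-\l v|\big)dx$. \qed

\section{{\bf Sharpness in the Frequency: Proof of Theorem~\ref{t.liouville}}}\label{s.liouville}

In this section we absorb $\l$ into the potential and write $L_V$, $N_V$, $\Sigma_V$. Let $\mathcal U_n$ be the set of $V\in C^\infty$ such that $L_V(\max\Sigma_V)<1/n$ and $dN_V(I)>n|I|^{1/n}$ for some open interval $I$. This set is open, because $L$ is upper semicontinuous, $\max\Sigma_V$ is continuous in $V$, and $dN_V$ is weakly continuous in $V$. By Baire's theorem, it suffices to show that each $\mathcal U_n$ is dense.

Fix $V_0\in C^\infty$. Take a sequence of convergents $p/q$ such that $\delta=\a-p/q$ satisfies $q^{-1}\log|\delta|\to-\infty$. Replacing $\a$ by $-\a$ does not change $\Sigma$, $N$ or $L$, so we may assume $\delta>0$. Constants $C$ now depend only on $V_0$. Call a function \emph{tame} if, for every $r$, its $C^r$ norm is at most $e^{C_rq}$. Any fixed positive power of $\delta$ times a tame function tends to $0$ in $C^\infty$.

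\subsection{The periodic problem}
Let $\Lambda(y)$ be the top of the spectrum for the periodic potential $V_0(y+np/q)$. After a translation, $\Lambda$ attains its maximum $E$ at $y=0$. Put
$$
V_1(y)=V_0(y)-e^{-q}(1-\cos2\pi qy).
$$
The added term is constant along periodic orbits. So the top $\Lambda_1$ for $V_1$ satisfies $E-\Lambda_1(y)\ge e^{-q}(1-\cos2\pi qy)$, with equality at $0$.

Let $P(y)$ be the transfer matrix over one period, for $V_1$ and energy $E$. Its trace $\Delta$ is $1/q$-periodic and tame. We claim that
\beq\label{disc}
P_{21}(y)\ge1/C,\qquad \Delta(y)-2\ge e^{-q}(1-\cos2\pi qy)/C,\qquad \Delta(0)=2 .
\eeq
At energy $\Lambda_1(y)$ there is a positive periodic solution $\phi$, and the equation bounds its consecutive ratios by $C$. The solution with $u_{-1}=0$ and $u_0=1$ is
$$
u_n=\phi_n\phi_{-1}\sum_{i=-1}^{n-1}(\phi_i\phi_{i+1})^{-1}.
$$
So at this energy $P_{21}=u_{q-1}\ge\phi_{-1}/\phi_0\ge1/C$. As a function of the energy, $P_{21}$ is a Dirichlet characteristic polynomial with all roots below $\Lambda_1(y)$, so it increases above $\Lambda_1(y)$. Likewise $\Delta-2$ is the characteristic polynomial of the periodic problem. It vanishes at $\Lambda_1(y)$, and its derivative is a sum of $q$ such Dirichlet polynomials. This proves (\ref{disc}).

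Let $\gamma=q^{-1}\operatorname{arccosh}(\Delta/2)$. Then $0\le\gamma\le C$ and $\int_0^{1/q}\gamma\ge e^{-Cq}$. Choose $s_+\in(0,1/q)$ that bisects this integral, and put
$$
s_-=s_+-1/q,\qquad \Phi(s)=-\Big|\int_0^s\gamma\Big|.
$$
The function $\Phi$ increases for $s<0$ and decreases for $s>0$, and $\Phi(s_-)=\Phi(s_+)\le-e^{-Cq}$. Choose $\eta=e^{-C'q}$, with $C'\ge1$ a constant so large that $|s_\pm|<1/q-4\eta$ and $\Phi\le\frac12\Phi(s_+)$ within distance $3\eta$ of $s_\pm$. From now on $C$ may depend on $C'$, except in terms of the form $C\eta$.

For $|s|\le1/q-\eta$, (\ref{disc}) gives $\Delta(s)-2=s^2d(s)$, with $d$ tame and $d\ge e^{-Cq}$. Hence
$$
\mu(s)=\tfrac12\big(\Delta-s\sqrt{d\,(\Delta+2)}\big)
$$
is a tame positive eigenvalue of $P(s)$, and $\log\mu=q\Phi'$. Since $P_{21}\ne0$, the corresponding Floquet solution can be normalized by $u_{-1}=1$, $u_{q-1}=\mu$. It is positive by the maximum principle, because $E$ lies above the Dirichlet spectrum.

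Put $m(s,j)=u_{j+1}/u_j$ for $j\in\Z/q\Z$. Then
$$
m(s,j)+\frac1{m(s,j-1)}=E-V_1(s+jp/q),\qquad\prod_jm(s,j)=\mu(s).
$$
In particular $1/C\le m\le C$. Moreover $m$ is tame in $s$, because $m(s,j-1)=(\mu(s)-P_{22})/P_{21}$ with $P$ evaluated at $s+jp/q$.

\subsection{The perturbed potential}
Each point of $\T$ is uniquely of the form $s+jp/q$ with $s\in[s_-,s_+)$. In these coordinates, the rotation by $\a$ is $(s,j)\mapsto(s+\delta,j+1)$. For $s\in[s_--2\eta,s_++2\eta]$, define
$$
\tilde V(s,j)=E-m(s,j)-\frac1{m(s-\delta,j-1)}=V_1(s+jp/q)+\delta\cdot(\text{tame}).
$$
Let $\chi(s)\in[0,1]$ be a tame cutoff, equal to $1$ on $[s_-+2\eta,s_+-2\eta]$ and to $0$ outside $[s_-+\eta,s_+-\eta]$. Put
$$
V=\chi\tilde V+(1-\chi)(V_1-\sqrt\delta).
$$
This is a smooth function on $\T$, and $V\to V_0$ in $C^\infty$ along our sequence. Also
\beq\label{margin}
\tilde V(s,j)-V(s+jp/q)\ge\tfrac12(1-\chi(s))\sqrt\delta\qquad\text{for }s\in[s_--\eta,s_++\eta].
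\eeq

We first show that $\max\Sigma_V\le E$, by IMS localization. Choose $\zeta\ge0$ supported in $[s_--\eta/2,s_++\eta/2]$, with $\sum_i\zeta(\cdot-i/q)^2=1$ and $|\zeta'|\le C/\eta$. Along the orbit of $x$, put $\zeta_i(n)=\zeta(x+n\delta-i/q)$. For finitely supported real $\psi$,
$$
\langle\psi,(E-H_x)\psi\rangle=\sum_i\langle\zeta_i\psi,(E-H_x)\zeta_i\psi\rangle-\sum_{n,i}\psi_n\psi_{n+1}\big(\zeta_i(n+1)-\zeta_i(n)\big)^2 .
$$
Near the support of $\zeta_i$, use the coordinate $s_n=x+n\delta-i/q$, and write $m_n$ and $\tilde V_n$ for the values along the orbit. For $\varphi=\zeta_i\psi$,
$$
\sum_n\big((E-\tilde V_n)\varphi_n^2-2\varphi_n\varphi_{n+1}\big)=\sum_n\big(m_n^{1/2}\varphi_n-m_n^{-1/2}\varphi_{n+1}\big)^2\ge0 .
$$
Let $\Omega$ be the set of $n$ for which $x+n\delta$ is within $\eta$ of $s_++\Z/q$. By (\ref{margin}), the first sum in the localization formula is at least $\frac12\sqrt\delta\sum_\Omega\psi_n^2$. The second is at most $C(\delta/\eta)^2\sum_\Omega\psi_n^2$ in modulus. Hence $H_x\le E$, and (\ref{thouless}) gives $L_V(\max\Sigma_V)\le L_V(E)$.

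\subsection{The exponent and the density of states}
A \emph{passage} is a maximal run of times $n_1\le n\le n_2$ with $s_n\in[s_-+2\eta,s_+-2\eta]$. Passages occur with frequency $q\delta$, and consecutive ones are separated by between $3\eta/\delta$ and $5\eta/\delta$ steps. On a passage $V=\tilde V$, so the recursion $U_{n+1}=m_nU_n$ defines a solution at energy $E$. Sum $\log m_n$ in blocks of $q$ steps and compare with the integral of $\Phi'$. After a normalization of $U$, this gives
$$
\log U_n=\Phi(s_n)/\delta+O(e^{Cq}).
$$

In the frames $(m_{n-1},1)^T,(1,0)^T$, the cocycle is triangular, with diagonal entries $m_{n-1}^{\pm1}$ and off-diagonal entry $1$. So the transfer matrix across a passage has norm at most
$$
C\sum_{n=n_1}^{n_2}\frac{U_{n_1}U_{n_2}}{U_n^2}\le\frac C\delta\exp\big(C\eta/\delta+e^{Cq}\big).
$$
Here we used $\Phi(s_n)\ge\min\{\Phi(s_{n_1}),\Phi(s_{n_2})\}$ and $|\Phi(s_{n_1})-\Phi(s_{n_2})|\le C\eta$. Adding the steps between passages, we obtain
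$$
L_V(E)\le Cq\eta+q\delta\big(e^{Cq}+\log(C/\delta)\big)\longrightarrow0 .
$$

Finally, restrict $U$ to a passage and extend it by zero. Since $\Phi(0)=0$ and $\Phi\le-e^{-Cq}$ at both ends, we have $\|(H_x-E)U\|\le\omega\|U\|$ with $\omega=\exp(-\delta^{-1/2})$. The supports of these vectors are far apart, so the same inequality holds on their span. Therefore $dN_V([E-\omega,E+\omega])\ge q\delta$. Thus $V\in\mathcal U_n$ for all large $q$ in our sequence. \qed

\section{{\bf Sharpness in the Smoothness: Proof of Theorem~\ref{t.smooth}}}\label{s.smooth}

Let $\mathcal O$ be a $C^{k-1}$ neighborhood of $\sin\pi kx$ in which every function has exactly $k$ zeros, all simple. For each $n$, the set of $v\in\mathcal O$ such that $L(0,\l)<(1-\Theta(\a)+1/n)\log\l$ for some $\l>n$ is open. We must show that it is dense. We first merge the $k$ zeros into one zero of order $k$ of an effective potential, and then flatten that zero.

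We use the following form of Whitney's extension theorem \cite{Wh}; see also \cite{Sh}. \emph{Let $X$ be a subset of a short interval, with at least $k+1$ points. If all divided differences of order at most $k$ of $g:X\to\R$ are bounded by $\sigma$, then $g$ has an extension of $C^{k-1}$ norm at most $C_k\sigma$.}

\subsection{Creating a zero of order $k$}
By density, we may assume that $v$ is smooth and that, after a translation, its zeros in cyclic order are $d_0\a,\dots,d_{k-1}\a$, where
$$
d_0=0,\qquad d_1\ge2,\qquad d_{i+1}\ge4kd_i .
$$
The slopes $a_i=v'(d_i\a)$ alternate in sign. Fix a small $\delta>0$, then a large integer $\ell\ge4kd_{k-1}$, and put $d_k=\ell+1$. Below, $\l\to\infty$. Constants may depend on $\ell$, but exponents of $\l$ do so only where this is displayed.

Let $v_\tau=v+\sum_{i<k}\tau_i\chi_i$. Here $\chi_i$ is smooth, equals $1$ near $d_i\a$, and vanishes near the other points $n\a$ with $|n|\le\ell$. Let $H_I(x)$ be the restriction to $I$ of the operator with potential $\l v_\tau$, and let $G_I=H_I^{-1}$. Suppose that $I\subset[-\ell,\ell]$ contains none of $d_0,\dots,d_{k-1}$. Then, in $C^k$ near $x=0$, the function $\l^{-|I|}\det H_I$ converges to a nonvanishing limit, and $G_I=O(1/\l)$.

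Let $I_i=[1,d_{i+1}-1]$. For $1\le i<k$, let $\l s_i$ be the Schur complement of $H_{I_i}$ at the site $d_i$:
$$
s_i=\tau_i+v(x+d_i\a)-\l^{-1}\big(G_{I_{i-1}}(d_i-1,d_i-1)+G_{(d_i,d_{i+1})}(d_i+1,d_i+1)\big).
$$
Then $\det H_{I_{i-1}}=\l^{d_i-1}\omega_i\,s_1\cdots s_{i-1}$, where $\omega_i$ converges in $C^k$ to a nonvanishing function. The corner entry of $G_I$ is $\pm1/\det H_I$. So the Schur formula gives
$$
G_{I_i}(1,1)-G_{I_{i-1}}(1,1)=\l T_i,\qquad T_i=\frac{\l^{-2d_i}}{\omega_i^2\,(s_1\cdots s_{i-1})^2\,s_i}.
$$
It follows that
\beq\label{effective}
F:=\frac{\det H_{[-\ell,\ell]}}{\l\det H_{[-\ell,-1]}\det H_{[1,\ell]}}=\tau_0+v(x)+O(\l^{-2})-\sum_{i=1}^{k-1}T_i ,
\eeq
with the error measured in $C^k$.

Put $\rho_0=1$, and define $\rho_i=\l^{-e_i}$ by $\rho_1\cdots\rho_{i-1}\,\rho_i^{i+1}=\l^{-2d_i}$. The growth of the $d_i$ gives $0<e_1<\dots<e_{k-1}$ and $e_i\le d_i$. Let $\theta$ range over a compact subset of $(\R\setminus\{0\})^{k-1}$. Choose $\tau_1,\dots,\tau_{k-1}$ successively so that $s_i(0)=\theta_i\rho_i$, and then choose $\tau_0$ so that $F(0)=0$.

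We claim that, for a small $c>0$,
\beq\label{si}
s_i=\tau_i+v(x+d_i\a)+O(\l^{-2})\qquad\text{in }C^k(|x|\le c\rho_{i-1}).
\eeq
This is clear for $i=1$. If it holds for $i-1$, then $|s_{i-1}|\ge c\rho_{i-1}$ on $|x|\le c\rho_{i-1}$. By the Schur formula, $G_{I_{i-1}}(d_i-1,d_i-1)$ differs from the same entry of $G_{(d_{i-1},d_i)}$ by
$$
(\det H_{(d_{i-1},d_i)})^{-2}(\l s_{i-1})^{-1}.
$$
The $C^k$ norm of this term is $O(\l^{-2(d_i-d_{i-1})+1}\rho_{i-1}^{-k-1})=O(1/\l)$. This proves (\ref{si}).

By (\ref{si}), uniformly in $\theta$ and in $C^k$ near $\xi=0$,
$$
T_i(\rho_i\xi)=\frac{\rho_i^i}{\rho_1\cdots\rho_{i-1}}\left(\frac{c_i}{(\theta_1\cdots\theta_{i-1})^2(\theta_i+a_i\xi)}+o(1)\right),\qquad c_i=\lim\omega_i(0)^{-2}>0 .
$$
In particular all the $\tau_i$ tend to $0$. They depend continuously on $\theta$.

For $1\le j<k$, multiply the coefficient of $x^j$ in (\ref{effective}) by $\rho_1\cdots\rho_{j-1}$. The contribution of $T_i$ then has size
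$$
\rho_i^{i-j}\,\frac{\rho_1\cdots\rho_{j-1}}{\rho_1\cdots\rho_{i-1}}.
$$
This equals $1$ for $i\in\{j-1,j\}$ and tends to $0$ otherwise. So the normalized coefficients converge uniformly in $\theta$. Up to nonzero factors, their limits are
\begin{gather*}
a_0+c_1a_1\theta_1^{-2}\qquad(j=1),\\
c_{j-1}a_{j-1}^j\theta_{j-1}^{-j-1}+c_ja_j^j\theta_{j-1}^{-2}\theta_j^{-j-1}\qquad(2\le j<k).
\end{gather*}
Since $a_{j-1}a_j<0$, we can make these vanish by solving successively for nonzero real $\theta_1,\dots,\theta_{k-1}$. The Jacobian at the solution is triangular and invertible. By Brouwer degree, for every large $\l$ there is a nearby $\theta$ for which
$$
F(0)=F'(0)=\dots=F^{(k-1)}(0)=0 .
$$
We fix this $\theta$ and the corresponding $\tau$.

\subsection{Flattening}
Choose $a>e_{k-1}$, independent of $\ell$, so large that on $J=(-\l^{-a},\l^{-a})$,
$$
|F^{(k)}|\le\l^{a-1},\qquad \l^{-\ell}|\det H_{[1,\ell]}|\ge\l^{1-a}.
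$$
Let $s$ run through a sequence with $q_{s+1}\|q_s\a\|_\T\to\Theta(\a)$, and define $\l$ by $|J|=\|q_s\a\|_\T$. Let $\chi(x)=\chi_*(\l^ax)$, where $\chi_*$ is a fixed cutoff supported in $(-1,1)$ and equal to $1$ on $[-1+\delta,1-\delta]$. By Taylor's formula, $\|\chi F\|_{C^{k-1}}=O(1/\l)$.

Since $v_\tau\to v$ in $C^k$, Sections~\ref{s.prelim}--\ref{s.cont} apply to $v_\tau$ at $z=0$, with uniform constants. Take $S'=\delta\log(1/\e)$ in Lemma~\ref{l.directions}, and put $X=X_\ell\cap J$. By (\ref{ldt}), $\Leb(J\setminus X)=o(|J|)$ provided that $\delta\ell>2ka$.

Let $\xi^+$ be the first row of $M_\ell^+\Pi^+$, and let $\xi^-$ be the first column of $\Pi^-M_\ell^-$. On $X$, define
$$
\varphi=\frac{\xi^+M\xi^-}{\xi_1^+\xi_1^-},
$$
where $\xi_1^\pm$ are the first components. We have $(M_I)_{11}=(-\e)^{|I|}\det H_I$. So if $\Pi^\pm$ were replaced by the identity, this expression would equal $-c_0F$, and each factor of its denominator would be at least $\l^{-a}$ in modulus. Lemma~\ref{l.directions} and Lemma~\ref{l.norm}(c) therefore give
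$$
\|\varphi+c_0F\|_Y=O(\l^{C_ka-\ell})\qquad\text{for all }Y\subset X\text{ with }|Y|\le k+1 .
$$
By Whitney's theorem, $\varphi$ extends to $J$ with $\|\varphi+c_0F\|_{C^{k-1}}=O(\l^{C_ka-\ell})$. If $\ell$ is large enough in terms of $k$ and $a$, then
$$
\tilde v=v_\tau+\chi\varphi/c_0\longrightarrow v\qquad\text{in }C^{k-1}.
$$

Let $\tilde M$ be the normalized cocycle of $\tilde v$, and let $X'=X\cap\{\chi=1\}$. On $X'$, the upper left entry of $M$ has been lowered by $\varphi$, so $\xi^+\tilde M\xi^-=0$. Since $\Pi^\pm$ have rank one and $\xi^\pm\ne0$, this means that $\Pi^+\tilde M\Pi^-=0$.

Put $T=\lfloor(q_{s+1}-1)/2\rfloor$. Visits of an orbit to $J$ are at least $q_{s+1}$ steps apart. So for $x\in X'\subset X_T$,
$$
\tilde M_{[-T,T]}=M_T^+\tilde MM_T^-=M_T^+(1-\Pi^+)\tilde MM_T^-+M_T^+\Pi^+\tilde M(1-\Pi^-)M_T^- .
$$
By Lemma~\ref{l.directions}, this matrix has norm at most $C\e^{(2-C_1\delta)T}$. Along almost every orbit, the blocks of length $2T+1$ centered at the visits to $X'$ are disjoint, and they occur with frequency $\Leb(X')\ge(1-2\delta)\|q_s\a\|_\T$. Every other factor $\tilde M$ has norm at most $2$. Hence the exponent for $\tilde v$ satisfies
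\begin{align*}
L(0,\l)&\le\big(1-(2-C_1\delta)T\Leb(X')\big)\log(1/\e)+C\\
&\le\big(1-\Theta(\a)+C_k\delta+o(1)\big)\log\l .
\end{align*}
Since $\delta$ is arbitrary, the required density follows. \qed

\appendix

\section{{\bf Proof of Lemmas~\ref{l.norm}--\ref{l.align}}}\label{s.app}

\begin{proof}[Proof of Lemma~\ref{l.norm}]
(a) Cut $\T$ at a longest gap of $Y$ to obtain the lift. By the Hermite--Genocchi formula, $|\tilde g[y_0,\dots,y_j]|\le\sup|\tilde g^{(j)}|/j!$ for every extension $\tilde g$. Conversely, Newton's interpolation polynomial multiplied by a fixed cutoff is an extension with the required bound.

(b) Glue extensions of the functions $g|_{Y_i}$ using cutoffs of $C^k$ norm at most $C_k\rho^{-k}$.

(c) The function $\prod_{y\in Y}(g-g(y))$ vanishes on $Y$. So $1/g$ equals a polynomial in $g$, of degree at most $k$ and with coefficients bounded by $C_k$, divided by $\prod_yg(y)$.

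(d) Divided differences of order at most $k$ of a $C^k$ function are continuous in the nodes, coincident nodes included. If the claim failed, (a) and compactness would give $t\in\CT$ and $k+1$ nodes, counted with multiplicity and lying in an interval of length less than $1$, at which the Hermite interpolant of $v-t$ vanishes. Then $t$ would be real, so $t\in\CJ$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.split}]
Fix a lift of $Y$, and use Lemma~\ref{l.norm}(a) for all its subsets. We prove the statement with exponent $p^{-|Y|}$ by induction on $|Y|$, allowing constant factors in the hypotheses. The case $Y=\varnothing$ is trivial.

Pick $y_0\in Y$. Since $\prod_i|F_i(y_0)|\le C\sigma$, one factor, say the first, satisfies $|F_1(y_0)|\le C\sigma^{1/p}$. Let $F=F_2\otimes\dots\otimes F_p$. On $Y'=Y\setminus\{y_0\}$, put $F_1'(y)=F_1[y_0,y]$. Then
$$
(F_1\otimes F)[y_0,y]=F_1'(y)\otimes F(y)+F_1(y_0)\otimes F[y_0,y].
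$$
Hence $\|F_1'\|_{Y'}\le C$ and $\|F_1'\otimes F\|_{Y'}\le C\sigma^{1/p}$. Apply the induction hypothesis to $F_1',F_2,\dots,F_p$ on $Y'$, and add $y_0$ to the first part $Y_1'$ of the resulting partition. Starting from $y_0$, the Newton coefficients of $F_1$ on $\{y_0\}\cup Y_1'$ are $F_1(y_0)$ followed by those of $F_1'$ on $Y_1'$. All of them obey the required bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.overlap}]
The left side of (\ref{rankone}) equals
$$
\sum_{m,n}P_{im}(\Gamma_{mj}\Gamma_{hn}-\Gamma_{mn}\Gamma_{hj})Q_{nl}.
$$
The bracket is $\pm\det\Gamma$ if $m\ne h$ and $n\ne j$, and is zero otherwise. For the second statement, take $P=M_{[d,e)}$, $\Gamma=M_{[c,d)}$ and $Q=M_{[a,c)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.visits}]
We have $q=q_s<h\le q_{s+1}$. For $0<n<h$, the best approximation property gives $\|n\a\|_\T\ge\|q\a\|_\T\ge e^{-bq}$. This proves the second claim. For $0<n<q$, it gives $\|n\a\|_\T\ge\|q_{s-1}\a\|_\T>1/(2q)$. Split the orbit into at most $2h/q$ blocks of length at most $q$. Each block has at most $1+2q\rho$ points in the arc.
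\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.align}]
Put $\rho=e^{-Kr}$ and $T_j=(10k)^jr$. Let $\mathcal G_j$ be the graph on $\{0,\dots,k\}$ in which $i$ and $i'$ are joined if $\|x_i-x_{i'}-n\a\|_\T<\rho$ for some $|n|\le T_j$. These graphs increase with $j$. So for some $j\le k$, the graphs $\mathcal G_j$ and $\mathcal G_{j+1}$ have the same components. Put $\ell'=2kT_j$.

Choose a root in each component. Following paths in $\mathcal G_j$, we find integers $|n_i|\le kT_j$ such that $y_i=x_i+n_i\a$ is within $k\rho$ of the point at the root. Let $0<|n|\le4\ell'$. If $i$ and $i'$ lie in different components, then $\|y_i-y_{i'}-n\a\|_\T\ge\rho$, because $5\ell'=T_{j+1}$. If they lie in the same component, then (\ref{arith}) and $K\ge5bR$ give
$$
\|y_i-y_{i'}-n\a\|_\T\ge e^{-4bRr}-2k\rho\ge\rho .
$$
Finally, $\rho\ge e^{-K\ell'}$.
\end{proof}

\end{document}
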